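\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\db}{\bar\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The trace formula on varieties]{Stable division and the Helton--Howe trace formula on arbitrary algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

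\begin{abstract}
We prove the Helton--Howe trace formula for the quotient Hilbert module of an arbitrary affine algebraic variety $V$. Let $m=\dim V$. On the corresponding quotient of the Hardy space, or of any weighted Bergman space of the ball $\B$, the antisymmetric sum of $2m$ Toeplitz operators with polynomial symbols $f_1,\dots,f_{2m}$ is of trace class, and its trace is $m!(2\pi i)^{-m}\int_{V\cap\B}df_1\wedge\dots\wedge df_{2m}$. The variety need not be homogeneous. It may be singular on the sphere, and it may be tangent to the sphere. Under a transversality condition that allows singularities, the formula also holds in the Drury--Arveson space. The proof rests on a continuous form of stable division and on an estimate showing that singular and tangential boundary points do not contribute.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}
Let $\cA=\C[z_1,\dots,z_d]$, let $\B$ be the unit ball of $\C^d$, and put $\rho(z)=1-|z|^2$. For $t\ge1$, let $H_t$ be the completion of $\cA$ in the inner product for which the monomials are orthogonal and
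\[
\|z^\alpha\|_t^2=\alpha!/(t)_{|\alpha|},\qquad (t)_n=t(t+1)\cdots(t+n-1).
\]
Its reproducing kernel is $(1-\ip{z,w})^{-t}$. Thus $H_1$ is the Drury--Arveson space and $H_d$ is the Hardy space. For $t>d$, $H_t$ is the Bergman space of the measure
\[
d\nu_t=c_t\rho^t\,d\tau,\qquad d\tau=\rho^{-d-1}\,d\vol,\qquad c_t=\frac{\Gamma(t)}{\pi^d\Gamma(t-d)}.
\]

Throughout, $V\subset\C^d$ is an algebraic variety, possibly reducible, of dimension $m$ with $1\le m<d$, and $I\subset\cA$ is the ideal of all polynomials vanishing on $V$. Let $M_t$ be the closure of $I$ in $H_t$, and let $P_t$ be the projection onto it. We write $Q_t$ both for the quotient module $H_t\ominus M_t$ and for the projection onto it. The index $t$ is often dropped. Let $Z_i$ be multiplication by $z_i$, and let $S_i=QZ_i|_Q$. For a polynomial $f=\sum c_{\alpha\beta}z^\alpha\bar z^\beta$ put
\[
T_f=\sum c_{\alpha\beta}\,QZ^{*\beta}Z^\alpha|_Q .
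\]
When $t\ge d$, this is the compression to $Q$ of multiplication by $f$.

\subsection{Traces on quotient modules}
The conjecture of Arveson \cite{Ar} and Douglas \cite{Do} asserts that the commutators $[S_i^*,S_j]$ lie in the Schatten class $\cL^p$ for all $p>m$. It was posed in order to attach geometric invariants to the tuple $S$. It has now been proved, for homogeneous submodules by Bruce and Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT1}, and for all polynomial submodules in \cite{DFT2}.

The basic numerical invariant of such a tuple is the trace of the antisymmetric sum
\begin{align*}
[A_1,\dots,A_{2m}]&=\sum_{\pi}\sgn(\pi)A_{\pi(1)}\cdots A_{\pi(2m)}\\
&=2^{-m}\sum_\pi\sgn(\pi)[A_{\pi(1)},A_{\pi(2)}]\cdots[A_{\pi(2m-1)},A_{\pi(2m)}],
\end{align*}
introduced by Helton and Howe \cite{HH}. The Arveson--Douglas theorem places $[T_{f_1},\dots,T_{f_{2m}}]$ in $\cL^p$ for every $p>1$. It does not say that the trace exists. We show that it does, and we compute it.

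\begin{definition}
A holomorphic polynomial vector field $\xi$ is \emph{tangent} to $V$ if $\xi I\subseteq I$. We call $V$ \emph{transversal} if for every $\zeta\in V\cap\partial\B$ there is a tangent field with $\ip{\xi(\zeta),\zeta}\ne0$. A weight $t$ is \emph{admissible} if $t\ge d$, or if $t\geq1$ and $V$ is transversal.
\end{definition}

A variety that is smooth along the sphere and meets it transversally is transversal in this sense. So is every quasi-homogeneous variety, whatever its singularities. For $t\ge d$ nothing is assumed about $V$.

\begin{theorem}\label{thm:main}
Let $t$ be admissible and let $f_1,\dots,f_{2m}\in\C[z,\bar z]$. Then the operator $[T_{f_1},\dots,T_{f_{2m}}]$ on $Q_t$ is of trace class, and
\begin{equation}\label{eq:main}
\tr[T_{f_1},\dots,T_{f_{2m}}]=\frac{m!}{(2\pi i)^m}\int_{V\cap\B}df_1\wedge\dots\wedge df_{2m}.
\end{equation}
\end{theorem}

The integral is over the smooth points of the $m$-dimensional components. By Wirtinger's formula for the volume we obtain the following.

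\begin{corollary}
For admissible $t$,
\[
\sum_{i_1<\dots<i_m}\tr[S_{i_1}^*,S_{i_1},\dots,S_{i_m}^*,S_{i_m}]=\frac{m!}{\pi^m}\vol_{2m}(V\cap\B).
\]
\end{corollary}

\begin{example}
The curve $(1-z_1)^2=z_2^3$ in $\C^2$ has a cusp at the boundary point $(1,0)$. Its tangent line there is tangent to the sphere, and yet the curve enters the ball at that point. By the corollary, $\tr([S_1^*,S_1]+[S_2^*,S_2])$ is $1/\pi$ times its area in $\B$ for all $t\ge2$, with no correction from the cusp.
\end{example}

\begin{example}
The theorem does not extend to all non-radical ideals. For the ideal $(z_2^2)\subset\C[z_1,z_2]$, the eigenvalues of $[S_2^*,S_2]$ are $\pm(n+t)^{-1}$, $n\ge0$, so this commutator is not of trace class.
\end{example}

\subsection{Earlier work}
For $V=\C^d$, formula \eqref{eq:main} is due to Helton and Howe \cite{HH} on the Hardy and Bergman spaces. Tang, Wang and Zheng \cite{TWZ} proved it for all $t\ge d$, and suggested that it be extended to quotient modules. Wang and Xia \cite{WX} studied Helton--Howe traces for analytic sets that are smooth along the sphere and transversal to it. In that setting, Fang, Wang and Xia \cite{FWX} proved the formula for sums of $2d$ operators on the submodule, Ding \cite{Di} obtained trace class results for antisymmetric sums on the quotient, and Xia \cite{Xi} showed that the commutators are of trace class for curves in the Drury--Arveson space. These results exclude singular and tangential boundary points.

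\subsection{Division, and the plan of the proof}
Shalit \cite{Sh} showed that essential normality follows if elements of a homogeneous ideal can be divided by its generators with control of norms. Y.~Wang \cite{Wa} developed this idea with local decompositions. We use a version in which the generators change continuously from point to point (Section \ref{sec:div}). Its uniformity comes from compactness of the family of rescaled ideals, an idea central to \cite{BD,DFT1,DFT2}. We combine this with a complex modelled on Beilinson's resolution of the diagonal \cite{Be}, and with the Berndtsson--Andersson weights in the form given in \cite{An}. We need weighted inequalities that Schatten class membership does not provide, so the main theorems of \cite{BD,DFT1,DFT2} are not used.

Near a smooth transversal point, $V\cap\partial\B$ has only $2m-1$ real dimensions, and this forces a cancellation in the antisymmetric sum. Sections \ref{sec:count}--\ref{sec:trace} show that the other points are negligible, which gives the trace class assertion. To compute the trace we follow the two steps of \cite{TWZ}. We show that it is unchanged when $t$ is replaced by $t+1$ (Section \ref{sec:weight}), and we let $t\to\infty$ (Section \ref{sec:limit}). The classical facts that we quote are listed in the appendix as (A1)--(A6).

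\section{Packets and Schatten classes}

We write $A\lesssim B$ for $A\le CB$. With $N=\sum z_i\partial_i$, we have on $H_t$
\begin{equation}\label{eq:comm}
Z_i^*=(N+t)^{-1}\partial_i,\qquad [Z_j^*,Z_i]=(N+t)^{-1}(\delta_{ij}-Z_iZ_j^*).
\end{equation}
For $\sigma<1$ define $H_\sigma$ by $\|u\|_\sigma=\|(N+1)^{(1-\sigma)/2}u\|_1$. For all real $\sigma$ and $\theta$, and fixed $t$,
\begin{equation}\label{eq:scale}
\|u\|_\sigma\approx\|(N+1)^{(t-\sigma)/2}u\|_t,\qquad |\ip{u,q}_t|\lesssim\|u\|_{t-2\theta}\|(N+1)^{-\theta}q\|_t .
\end{equation}
An operator has \emph{order} $a$ if it maps $H_\sigma$ boundedly into $H_{\sigma+2a}$ for the values of $\sigma$ in question. By \eqref{eq:comm}, the operators $Z^{*\alpha}$ belonging to two weights differ by an operator of order $-1$.

\subsection{Packets}
The invariant metric of $\B$ is
\[
|v|_w^2=|v|^2/\rho(w)+|\ip{v,w}|^2/\rho(w)^2 ,
\]
and its volume form is $d\tau$. Its balls will be called invariant balls. For a polynomial $p$ put $|p|_w=\sup\{|p(z)|:|z-w|_w\le1\}$. These two norms together define a norm $|\cdot|_w$ on differential forms at $w$ whose coefficients are polynomials in $z$ of bounded degree.

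Let $h^\sharp(w)$ be the supremum of $|h|$ on the invariant ball of radius $1$ about $w$. For holomorphic $h$, the mean value inequality gives, uniformly in $r$,
\begin{equation}\label{eq:sharp}
\int(h^\sharp)^2\rho^\sigma d\tau\lesssim\|h\|_\sigma^2\quad(\sigma>d),\qquad
\int_{r\le\rho\le2r}(h^\sharp)^2\rho^d d\tau\lesssim\|h\|_d^2 .
\end{equation}

Put $\kappa_w(z)=\rho(w)/(1-\ip{z,w})$. A \emph{packet of decay $b$ at $w$} is a holomorphic function $e$ on $\{|z|<1+\rho(w)/4\}$ with $|e|\le|\kappa_w|^b$. On that ball
\begin{equation}\label{eq:kappa}
|\kappa_w(z)|\le4,\qquad 1+|z-w|_w\lesssim|\kappa_w(z)|^{-1}.
\end{equation}

\begin{lemma}\label{lem:packet}
Let $e_w$, $w\in\B$, be a measurable family of packets of decay $b$.
\begin{enumerate}
\item[(a)] If $\deg p=k<b$, then $pe_w$ is $C|p|_w$ times a packet of decay $b-k$. If $b>1$, then $(N+t)^{-1}e_w$ is $C\rho(w)$ times a packet of decay $b-1$.
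\item[(b)] If $\sigma\in\mathbb R$ and $b$ is large in terms of $\sigma$, then
\[
\|e_w\|_\sigma^2\lesssim\rho(w)^\sigma,\qquad \Big\|\int c(w)e_w\,d\tau(w)\Big\|_\sigma^2\lesssim\int|c|^2\rho^\sigma d\tau .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The first part of (a) follows from \eqref{eq:kappa}. For the second, use $(N+t)^{-1}e(z)=\int_0^1e(rz)r^{t-1}dr$, together with $|1-r\zeta|\gtrsim|1-\zeta|+1-r$ for $|\zeta|\le1$.

For (b), choose an integer $\ell\geq0$ with $\sigma+2\ell>d$. Then $\|u\|_\sigma\approx\sum_{|\alpha|\le\ell}\|\partial^\alpha u\|_{\sigma+2\ell}$. Cauchy's estimate gives $|\partial^\alpha e_w|\lesssim\rho(w)^{-\ell}|\kappa_w|^b$ on $\B$. Now apply (A1) with exponent $\sigma+2\ell$.
\end{proof}

\subsection{Families of operators}
Fix an admissible weight $t_0$. For a family $Y=(Y_t)$ of operators indexed by $t\in t_0+\mathbb N$, and for $0<p<\infty$, put
\[
\|Y\|_{(p)}=\sup_t\big(\|Y_t\|+t^{-m/p}\|Y_t\|_{\cL^p}\big).
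\]
Let $\cS^p$ be the class of families for which this is finite, and put
\[
\cS^{p+}=\bigcap_{q>p}\cS^q,\qquad \cS^{p-}=\bigcup_{q<p}\cS^q .
\]
These classes increase with $p$ and satisfy H\"older's inequality. For single operators we write $\cL^{p\pm}$. The singular values of an operator are denoted by $\mu_j$.

Let $\Lambda=t/(N+t)$, and let $E_n$ be the projection onto the polynomials of degree at most $n$. Since $Q$ annihilates $I$, the rank of $QE_n$ is bounded by the affine Hilbert function of $I$, which is $O((n+1)^m)$; compare \cite{DFT2}. Hence $\mu_j(\Lambda^aQ)\le(t/(n+t))^a$ for $j>C(n+1)^m$. For $a>0$ we get
\begin{equation}\label{eq:rank}
\Lambda^aQ\in\cS^{(m/a)+},\qquad (N+t)^{-a}\in\cS^{(d/a)+},
\end{equation}
the second by summing the eigenvalues.

\begin{lemma}\label{lem:split}
Let $q<p_0$ and $\delta,K>0$. Suppose that for all $p>p_0$ close to $p_0$, and all $\varepsilon\in(0,1]$, we can write $Y=Y_1+Y_2$ with $\|Y_1\|_{(p)}\le C_p\varepsilon^\delta$ and $\|Y_2\|_{(q)}\le C_p\varepsilon^{-K}$. Then $Y\in\cS^{p_0-}$. The same holds for a single operator.
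\end{lemma}
\begin{proof}
The family $Y$ is bounded. For $x=j/t^m\ge1$ we have $\mu_{2j}(Y_t)\lesssim\varepsilon^\delta x^{-1/p}+\varepsilon^{-K}x^{-1/q}$. Take $\varepsilon=x^{-\eta}$ with $0<K\eta<1/q-1/p_0$, and then take $p$ with $1/p+\eta\delta>1/p_0$.
\end{proof}

\section{Stable division with moving generators}\label{sec:div}

\subsection{Local division}
Let $\mathsf S=\C[z_0,\dots,z_d]$ and let $I^h$ be the homogenization of $I$. Let $\mathcal X$ be the set of homogeneous ideals of $\mathsf S$ with the same Hilbert function as $I^h$. It is closed in a product of Grassmannians, so it is compact. It contains the homogenization of every image of $I$ under an invertible affine change of variables. By (A2) there is $D\ge d$ such that, for all $\fa\in\mathcal X$, the minimal free resolution of $\mathsf S/\fa$ involves only summands $\mathsf S(-a)$ with $a\le D$.

For $\fa\in\mathcal X$, let $\mathcal C_j(\fa)$ be the sheaf of holomorphic $j$-forms in $w\in\C^d$ with values in the finite dimensional space $(\mathsf S/\fa)_{D-j}$. We give this space the quotient norm from a fixed inner product on $\mathsf S_{D-j}$. Let $\iota:\mathcal C_j\to\mathcal C_{j-1}$ be contraction with $\sum_i(w_iz_0-z_i)\partial/\partial w_i$.

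\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] The complex $\mathcal C_\bullet(\fa)$ is exact in positive degrees. If $\fa=I^h$ and the germ $h(w)$ vanishes on $V$, then $h(w)z_0^D$ lies in the image of $\iota$.
\item[(b)] For every $r>0$ there are $r',C>0$, independent of $\fa$, with the following property. If a section $\omega$ of $\mathcal C_j(\fa)$ on $\{|w|<r\}$ is locally in the image of $\iota$, then $\omega=\iota\omega'$ on $\{|w|<r'\}$ with $\sup|\omega'|\le C\sup|\omega|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Form the same complex with $\mathsf S(-a)$, $a\le D$, in place of $\mathsf S/\fa$. At each $w$ it is a graded piece of the Koszul complex of $d$ independent linear forms. So it is a resolution of the sheaf $\mathcal O$, the augmentation being evaluation at $(1,w)$. Apply this to each term of the minimal resolution of $\mathsf S/\fa$. The resulting double complex shows that $\mathcal C_\bullet(\fa)$ has the homology of that resolution, dehomogenized and tensored with $\mathcal O$. Both operations are exact. Thus the only homology is $\mathcal O/\fa(1,w)\mathcal O$, in degree $0$. The second assertion follows from (A3).

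(b) Fix $\fa_0$. By (A4) there is a compact neighbourhood $F\subset\{|w|<r\}$ of $0$ on which the Banach spaces of sections of $\mathcal C_\bullet(\fa_0)$ carry a bounded operator $K$ with $\iota K+K\iota=1$ in positive degrees. For $\fa$ near $\fa_0$, identify $\fa_k^\perp$ with $(\fa_0)_k^\perp$, for $k\le D$, by orthogonal projection. The differential $\iota$ of $\fa$ is then close in norm to that of $\fa_0$, so $U=\iota K+K\iota$ satisfies $\|1-U\|\le1/2$ in positive degrees.

By Cartan's Theorem B, $\omega=\iota x$ on $F$ for some $x$. The section
\[
x'=x-\iota Kx=K\omega+(1-U)x
\]
is another solution, and $\|x'\|\le\|K\|\|\omega\|+\|x\|/2$. For $\omega\neq0$, iteration gives a solution of norm at most $3\|K\|\|\omega\|$. Finitely many such neighbourhoods cover $\mathcal X$.
\end{proof}

From now on $z_0=1$. Then $\mathcal C_j(I^h)$ consists of forms whose coefficients are polynomials of degree at most $D-j$, taken modulo $I$, and $\iota$ is contraction with $\sum(w_i-z_i)\partial/\partial w_i$. The construction commutes with affine maps applied to $z$ and $w$ together. Use an affine map that takes the unit ball to $\{|z-\lambda|_\lambda<1\}$. We see that part (b) holds on small invariant balls about any $\lambda\in\B$, in the norm $|\cdot|_\lambda$, with constants independent of $\lambda$.

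Put $\Delta(w)=\inf\{|v-w|_w:v\in V\}$. Points of $V$ outside $\B$ are included here.

\begin{corollary}\label{cor:far}
For $w\in\B\setminus V$ there is $f_w\in I$, of degree at most $D$, such that $|1-f_w(z)|\lesssim y+y^D$, where $y=|z-w|_w/\Delta(w)$.
\end{corollary}
\begin{proof}
Choose affine coordinates $x$, centred at $w$, with $|x|=y$. In these coordinates $V$ misses the unit ball. Apply Lemma \ref{lem:local} to the constant section $1$ and evaluate at the centre. We get $1\equiv\sum x_ip_i(x)$ modulo $I$, where the $p_i$ have degree less than $D$ and uniformly bounded coefficients.
\end{proof}

\subsection{Global division}
\begin{theorem}\label{thm:div}
Fix $s>d$. Let $h$ be holomorphic on $\B$ and vanish on $V\cap\B$. There are polynomials $p_w\in I$ and a $(d,d-1)$-form $R$ in $w$ whose coefficients are polynomials in $z$, all smooth in $w$ and of degree at most $D+d$ in $z$, such that
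\begin{equation}\label{eq:div}
h(w)\kappa_w^s\,d\tau=p_w\kappa_w^s\,d\tau+\db_w(\kappa_w^sR),\qquad |p_w|_w+|R|_w\lesssim h^\sharp(w).
\end{equation}
\end{theorem}
\begin{proof}
Put $r_0=1/2$. Let $r_{j+1}<r_j/2$ be the radius that the invariant form of Lemma \ref{lem:local}(b) assigns to $r_j/2$. Take a maximal $\eta$-separated set of points $\lambda$ in the invariant metric, with $\eta=r_d/100$. Take a smooth partition of unity $\chi_\lambda$, subordinate to the balls of radius $2\eta$, with $|d\chi_\lambda|_w\lesssim1$. Consider only tuples of points whose functions $\chi_\lambda$ have a common point of support.

By induction on $j\le d$ we find sections $\omega_{\lambda_0\dots\lambda_{j-1}}$ of $\mathcal C_j$, on the ball of radius $r_j$ about $\lambda_0$, with
\[
\iota\omega_\lambda=h,\qquad \iota\omega_{\lambda_0\dots\lambda_j}=\sum_i(-1)^i\omega_{\lambda_0\dots\hat\lambda_i\dots\lambda_j}.
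\]
Indeed, each alternating sum is annihilated by $\iota$, so Lemma \ref{lem:local} applies. For $j=d$ the alternating sum is zero, since $\iota$ is injective on $\mathcal C_d$. All these sections are $O(h^\sharp(w))$ for $w$ in the common support. Lift them to holomorphic forms with polynomial coefficients and the same bounds, and put
\[
\Xi_j=\pm\sum\chi_{\lambda_0}\db\chi_{\lambda_1}\wedge\dots\wedge\db\chi_{\lambda_{j-1}}\wedge\omega_{\lambda_0\dots\lambda_{j-1}},\qquad \Xi=\sum_{j=1}^d\Xi_j .
\]
Since $\sum\chi_\lambda=1$ and $\sum\db\chi_\lambda=0$, the signs can be chosen so that $\iota\Xi_1\equiv h$ and $\iota\Xi_{j+1}\equiv\db\Xi_j$ modulo $I$, where $\Xi_{d+1}=0$. With the antiderivation $\nabla=\iota-\db$, this says that
\[
\nabla\Xi=h-q,\qquad |\Xi|_w+|q|_w\lesssim h^\sharp(w),
\]
where $q$ is a form with coefficients in $I$.

Put $u=1/\kappa_w$ and $\Omega=\db\big(\rho^{-1}\sum\bar w_i\,dw_i\big)$. Contracting the $1$-form in parentheses gives $u-1$, so $\iota\Omega=-\db u$. It follows that
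\[
g=\sum_{k=0}^d\frac{(s-d)_k}{k!}\,u^{d-s-k}\,\Omega^k
\]
satisfies $\nabla g=0$. Hence $\nabla(\Xi\wedge g)=hg-q\wedge g$. In bidegree $(d,d)$ this reads
\[
hg_{d,d}=(q\wedge g)_{d,d}-\db(\Xi\wedge g)_{d,d-1}.
\]
Now $\Omega^d$ is a nonzero constant multiple of $d\tau$, the norm $|\Omega|_w$ is constant, and $u$ is a polynomial in $z$ of degree at most one with $|u|_w\le2$. This gives \eqref{eq:div}.
\end{proof}

Below, $s$ is always taken so large that Lemma \ref{lem:packet} applies to all the packets and norms that occur. Let
\[
\mathsf T_\varphi h=c_s\int\varphi(w)h(w)\kappa_w^s\,d\tau(w)
\]
be the Toeplitz operator of $H_s$. For smooth compactly supported $\varphi$, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\mathsf T_\varphi h=c_s\int\varphi\,p_w\kappa_w^s\,d\tau+v_\varphi,\qquad v_\varphi=-c_s\int\db\varphi\wedge\kappa_w^sR .
\end{equation}
Let $\chi_n=\chi(n\rho)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then $|\db\chi_n|_w\lesssim1$. If $h\in H_t$, then $h^\sharp\lesssim\rho^{-t/2}$. Inserting $\chi_n\varphi$ and letting $n\to\infty$, we find that \eqref{eq:stokes} holds pointwise in $\B$ for all $\varphi\in C^\infty(\overline\B)$. For such $\varphi$ we have $|\db\varphi|_w\lesssim\rho^{1/2}$. So Lemma \ref{lem:packet} and \eqref{eq:sharp} give
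\begin{equation}\label{eq:v}
\mathsf T_\varphi h-v_\varphi=0\text{ on }V\cap\B,\qquad \|v_\varphi\|_\sigma\lesssim\|h\|_{\sigma+1}\quad(\sigma>d-1).
\end{equation}
The case $\varphi=1$ is the stable division formula
\begin{equation}\label{eq:atomic}
h=c_s\int p_w\kappa_w^s\,d\tau(w).
\end{equation}
Its truncations by $\chi_n$ converge in $H_\sigma$ if $h\in H_\sigma$ and $\sigma>d$.

\section{Singular and tangential points}\label{sec:count}

Let $V^\circ$ be the set of smooth points of $V$, of local dimension $m$, at which $d(\rho|_V)\ne0$. We define two nonnegative polynomials in $z,\bar z$ that are positive on $V^\circ$.

Put $c=d-m$ and fix generators of $I$. For each choice $g_1,\dots,g_c$ among them, form the coefficient matrix of the $2c+1$ one-forms $dg_i$, $d\bar g_i$, $d\rho$. Let $G_1=\sum|\mathfrak m|^{4m}$, summed over all maximal minors $\mathfrak m$ of these matrices.

Next, let $\xi_i$ be finitely many generators of the $\cA$-module of tangent fields. They span the tangent space at each smooth point. Put $a_i(z)=\ip{\xi_i(z),z}$ and $G_2=\sum|a_i|^2$. Finally, put
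\[
G=G_1G_2,\qquad B_\varepsilon=\{w\in\B:G(w)+\rho(w)\le\varepsilon\},\qquad \Theta_t=(1+\sqrt t\,\Delta)^{-J}.
\]

\begin{lemma}\label{lem:count}
If the integer $J$ is large, there is $\delta>0$ such that for $t\ge1$ and $0<2r\le\varepsilon\le1$,
\begin{equation}\label{eq:count}
t^{d-m}\int_{B_\varepsilon\cap\{r<\rho\le2r\}}\Theta_t\,d\tau\lesssim r^{-m}\varepsilon^\delta .
\end{equation}
Moreover, for compact $F\subset\{\rho\ge\eta\}$ with $\eta>0$,
\begin{equation}\label{eq:interior}
\limsup_{t\to\infty}t^{d-m}\int_F\Theta_t\,d\tau\le C_\eta\vol_{2m}(V\cap F).
\end{equation}
\end{lemma}
\begin{proof}
It suffices to treat the distance to one irreducible component $V'$, of dimension $e\le m$. Let $\beta(z)$ be the length of the projection of $z$ onto $T_zV'$, so that $|\nabla(\rho|_{V'})|=2\beta$. We first show that for $0<a\le1$ and $b>0$,
\begin{equation}\label{eq:geom}
\int_{V'\cap\{|\rho|\le a,\ G\le b\}}(1+\beta^2/a)\,d\vol_{2e}\lesssim
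\begin{cases}1,&e<m,\\ b^\gamma,&e=m,\end{cases}
\end{equation}
for some $\gamma>0$. By the coarea formula, the term $\beta^2/a$ contributes at most the supremum of $\int\beta\,d\vol_{2e-1}$ over the level sets of $\rho$ in the region. The level sets have bounded volume by (A5). This settles the case $e<m$.

Let $e=m$, and work in $V'\cap\{|z|\le2\}$. Let $\Sigma$ be the set of singular points of $V$ there. Its real dimension is at most $2m-2$. The zero set of $G$ lies in $\Sigma\cup\{\beta=0\}$. It has dimension at most $2m-1$, because $|z|^2$ is strictly plurisubharmonic. By (A5), the set $\{G\le b\}$ lies within distance $x=Cb^\gamma$ of the zero set. So it has volume $O(x^{1-2m}x^{2m})=O(x)$. In the same way, the part of a level set within distance $x$ of $\Sigma$ has volume $O(x)$. The function $\beta\min(1,\operatorname{dist}(\cdot,\Sigma))$ is continuous and semialgebraic, and it vanishes where $G$ does. It is therefore $O(G^{2\gamma})$, after decreasing $\gamma$. So $\beta\lesssim b^\gamma$ on the rest of the level set in the region. This proves \eqref{eq:geom}.

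For $z\in\C^d$ put $\|v\|_z^2=t(|v|^2/r+|\ip{v,z}|^2/r^2)$. Let $r<\rho(w)\le2r$, so that $\|v\|_w\approx\sqrt t\,|v|_w$. Put $L=L(z,w)=1+\|z-w\|_w$. Then $|z-w|\le\sqrt r\,L$. Hence each of the norms $\|\cdot\|_z$ and $\|\cdot\|_w$ is at most $CL$ times the other. Apply Lelong's inequality, in the norm $\|\cdot\|_w$, to the unit ball about a nearest point of $V'$. Passing to the norm $\|\cdot\|_z$, we get
\[
\Theta_t(w)\lesssim\int_{V'}L^{-J+2e}\,(t/r)^e(1+\beta^2/r)\,d\vol_{2e}(z).
\]
For fixed $z$, the measure $t^dd\tau(w)$ is at most $CL^{2d}$ times the Lebesgue measure of $\|\cdot\|_z$, and $1+\|z-w\|_z\lesssim L^2$. So $\int L^{-J/2+2e}\,t^dd\tau(w)\lesssim1$ when $J$ is large. For $A\subseteq\{r<\rho\le2r\}$, Fubini's theorem now gives
\begin{equation}\label{eq:fubini}
t^d\int_A\Theta_t\,d\tau\lesssim(t/r)^e\int_{V'}\Big(\inf_{w\in A}L(z,w)\Big)^{-J/2}(1+\beta^2/r)\,d\vol_{2e}(z).
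\end{equation}
Dominated convergence yields \eqref{eq:interior}.

Now let $A\subseteq B_\varepsilon$. On the set where $2^k\le\inf L<2^{k+1}$ we have $|\rho(z)|\le a=C4^kr$ and $G(z)\le b=C2^{Ck}\varepsilon^{1/2}$. If $a\le1$, use \eqref{eq:geom}, at the cost of a factor $a/r$. If $a>1$, then $\varepsilon\ge r\gtrsim4^{-k}$ and $|z|\lesssim2^k$. In that case the integral of $1+\beta^2/r$ over the set is $O(2^{Ck}\varepsilon)$ by (A5). For large $J$ the sum over $k$ converges. When $e<m$, note also that $(t/r)^e\le\varepsilon(t/r)^m$. This proves \eqref{eq:count}.
\end{proof}

Fix such a $J$. Let $k_w$ be the normalized reproducing kernel of $H_t$.

\begin{lemma}\label{lem:small}
Define $\cW:H_t\to L^2(\tau)$ in one of two ways:
\begin{enumerate}
\item[(i)] $t$ is fixed and $\cW u(w)=\rho(w)^{-t/2}\ip{u,e_w}_t$, for a measurable family of packets of sufficiently large decay;
\item[(ii)] $t$ is sufficiently large and $\cW u(w)=c_t^{1/2}\ip{u,k_w}_t$.
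\end{enumerate}
Then for $0<\theta\le1/2$, $p>m/\theta$ and $0<\varepsilon\le1$,
\[
t^{-m/p}\|\rho^\theta1_{B_\varepsilon}\cW Q\|_{\cL^p}\lesssim\varepsilon^{\delta/p}.
\]
In case (ii) the constant is independent of $t$, and $\|Qk_w\|^2\lesssim\Theta_t(w)$.
\end{lemma}
\begin{proof}
In case (i), $\cW$ is bounded by Lemma \ref{lem:packet}(b). When $\Delta(w)\ge1$ we have $Qe_w=Q\big((1-f_w)^Je_w\big)$. So Corollary \ref{cor:far} and Lemma \ref{lem:packet} give $\|Qe_w\|^2\lesssim\rho^t\Theta_t$.

In case (ii), $\cW$ is an isometry and $c_t\lesssim t^d$. Let $\Phi$ be the involution of $\B$ exchanging $0$ and $w$. It carries $\nu_t$ to $|k_w|^2\nu_t$, and $|\Phi(x)-w|_w=|x|/|1-\ip{x,w}|\le2|x|/\rho(x)$. If $\sqrt t\,\Delta(w)\ge1$, then
\[
\|Qk_w\|^2\le\|(1-f_w)^Jk_w\|^2\lesssim(\sqrt t\,\Delta(w))^{-2J}\int\Big(1+\frac{\sqrt t\,|x|}{\rho(x)}\Big)^{2JD}d\nu_t(x).
\]
The integral is bounded for large $t$.

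In both cases let $A_r=B_\varepsilon\cap\{r<\rho\le2r\}$. The operators $1_{A_r}\cW Q$ are uniformly bounded. By \eqref{eq:count}, their squared Hilbert--Schmidt norms are $O(t^mr^{-m}\varepsilon^\delta)$. Since $p\ge2$, the same bound holds for the $p$-th powers of their $\cL^p$ norms. It remains to sum $r^{\theta-m/p}$ over $r=2^{-k}\varepsilon$, $k\ge1$.
\end{proof}

\section{Weighted estimates for the quotient module}\label{sec:est}

If $I$ is not homogeneous, functions of $N$ need not preserve it. Away from the zeros of $G_2$, tangent fields can stand in for $N$. A related invariance of rescaled ideals in the normal direction appears in \cite[Section 3]{DFT2}. Put $\psi=\min\big(1,(\rho/G_2)^{1/2}\big)$.

\begin{lemma}\label{lem:field}
Fix $t\ge1$ and an integer $k\ge1$. Let $p\in I$, with $\deg p\le D+d$ and $|p|_w\le1$. Then
\[
(N+t)^{-k}(p\kappa_w^s)\in C\rho(w)^k\psi(w)\,e+M_t,
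\]
where $e$ is a packet at $w$, depending measurably on $w$ and $p$, whose decay tends to infinity with $s$.
\end{lemma}
\begin{proof}
Write $\rho=\rho(w)$ and $\psi=\psi(w)$. We show, for $p\in I$ of any bounded degree, that
\begin{equation}\label{eq:step}
(N+t)^{-1}(p\kappa_w^s)=\rho\,p'\kappa_w^s+C\rho\psi\,e,
\end{equation}
where $p'\in I$ has bounded degree and $|p'|_w\lesssim1$. Iteration and Lemma \ref{lem:packet}(a) then finish the proof. If $|w|<1/2$ or $\rho>G_2(w)$, then $\psi\gtrsim1$ and we take $p'=0$.

Otherwise, rotate $w$ onto the first axis and use the coordinates $u=1/\kappa_w$ and $x_j=z_j/\sqrt\rho$, $j\ge2$. Write $O(\psi)$ for a polynomial, or a differential operator, of bounded degree whose coefficients in these coordinates are $O(\psi)$. Choose $i$ with $|a_i(w)|$ maximal, and put $\xi=-\rho\,\xi_i/a_i(w)$. Since $z-w=O(\sqrt\rho)$,
\[
\xi=\partial_u+O(\psi),\qquad -\rho(N+t)=\partial_u+O(\psi).
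\]
Let $U_j$ be the multiple of $u^{j-s}$ whose $j$-th derivative is $u^{-s}$, and put
\[
v=\sum_{j=0}^{\deg p}(-1)^j(\xi^jp)\,U_{j+1}.
\]
Then $v=-p'\kappa_w^s$ with $p'\in I$. If $\xi$ were $\partial_u$, the sum for $\partial_uv$ would telescope to $pu^{-s}$. Hence $-\rho(N+t)v=p\kappa_w^s+O(\psi)\kappa_w^s$. Apply $(N+t)^{-1}$ and Lemma \ref{lem:packet}(a) to get \eqref{eq:step}.
\end{proof}

Let $\jmath:H_t\to H_{t+1}$ be the inclusion. Note that $\jmath^*h=t(N+t)^{-1}h$.

\begin{proposition}\label{prop:est}
Let $t$ be admissible, and let $\alpha$ be a multi-index.
\begin{enumerate}
\item[(a)] $M_t$ consists of all $h\in H_t$ that vanish on $V\cap\B$.
\item[(b)] For $h\in I$, $q\in Q_t$ and $0<\theta<1/2$,
\[
\|Q_tZ^{*\alpha}h\|_t\lesssim\|h\|_{t+1},\qquad \|P_tZ^\alpha q\|_t\lesssim\|(N+t)^{-\theta}q\|_t .
\]
If $t>d$, one may take $\theta=1/2$.
\item[(c)] $P_{t+1}\jmath Q_t\in\cL^{2m-}$.
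\end{enumerate}
\end{proposition}

\begin{proof}[Proof for $t\ge d$]
(a) Take $\varphi=\chi_n$ in \eqref{eq:stokes}. The operators $\mathsf T_{\chi_n}$ multiply monomials by numbers in $[0,1]$. The functions $v_{\chi_n}$ are bounded in $H_t$, by \eqref{eq:sharp} and Lemma \ref{lem:packet}. So the elements $c_s\int\chi_np_w\kappa_w^s\,d\tau$ of $M_t$ are bounded. They converge pointwise, hence weakly, to $h$.

(b) The operators $Z^{*\alpha}$ and $\mathsf T_{\bar w^\alpha}$ differ by an operator of order $-1$. By (a) and \eqref{eq:v}, $Z^{*\alpha}h\in v+M_t$, where $\|v\|_\sigma\lesssim\|h\|_{\sigma+1}$ for $d-1<\sigma\le t$. The choice $\sigma=t$ gives the first inequality. The choice $\sigma=t-2\theta$, with \eqref{eq:scale}, gives $|\ip{h,Z^\alpha q}_t|\lesssim\|h\|_t\|(N+t)^{-\theta}q\|_t$, which is the second.

(c) Let $h\in M_{t+1}$, and use \eqref{eq:atomic} in $H_{t+1}$. Expand $p_w$ in a basis of $\{p\in I:\deg p\le D+d\}$ that depends measurably on $w$ and is orthonormal for a Hilbert norm uniformly equivalent to $|\cdot|_w$. Apply Lemma \ref{lem:field}, with $k=1$, to each basis element. Since $\ip{h,q}_{t+1}=t\ip{(N+t)^{-1}h,q}_t$, the Cauchy--Schwarz inequality and \eqref{eq:sharp} give
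\[
\|P_{t+1}q\|_{t+1}\lesssim\sum_l\|\rho^{1/2}\psi\,\cW_lq\|_{L^2(\tau)}\qquad(q\in Q_t)
\]
for finitely many operators $\cW_l$ as in Lemma \ref{lem:small}(i). Split each $\rho^{1/2}\psi\cW_lQ$ into its parts on and off $B_\varepsilon$. The first has $\cL^p$ norm $O(\varepsilon^{\delta/p})$ for $p>2m$. Off $B_\varepsilon$ we have $\psi\lesssim(\rho/\varepsilon)^{1/2}$. By Lemma \ref{lem:packet}(b) with $\sigma=t-2$, and \eqref{eq:scale}, we have $\|\rho\cW_lq\|\lesssim\|\Lambda q\|_t$. So the second part has $\cL^{3m/2}$ norm $O(\varepsilon^{-1/2})$, by \eqref{eq:rank}. Apply Lemma \ref{lem:split}.
\end{proof}

\begin{proof}[Proof for transversal $V$ and $1\le t<d$]
The fields $g\partial_j$ with $g\in I$ are tangent, so $G_2>0$ on the whole sphere. Thus $G_2+\rho>0$ on $\overline\B$, and $\psi\lesssim\rho^{1/2}$. We claim that if $\ell\in\{0,1\}$ and $h\in H_{t+2\ell}$ vanishes on $V\cap\B$, then
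\begin{equation}\label{eq:transv}
(N+t)^{-\ell}Z^{*\alpha}h\in v+M_t,\qquad \|v\|_\sigma\lesssim\|h\|_{\sigma+2\ell+1}\quad(t-2\le\sigma\le t).
\end{equation}
Call a function \emph{small} if it obeys this bound.

Fix $k$ with $t+2k>d+2$. For a word $\gamma=(i_1,\dots,i_k)$ put $\xi^\gamma=\xi_{i_1}\cdots\xi_{i_k}$ and $a^\gamma=a_{i_1}\cdots a_{i_k}$. By \eqref{eq:comm}, $\xi^\gamma-\mathsf T_{a^\gamma}(N+t)^k$ has order $k-1$. The smooth functions $\varphi_\gamma=\bar w^\alpha\,\overline{a^\gamma}\,(G_2+\rho)^{-k}$ satisfy $\sum\varphi_\gamma a^\gamma=\bar w^\alpha+O(\rho)$. For smooth $\varphi$ and $f$, the operator $\mathsf T_\varphi\mathsf T_f-\mathsf T_{\varphi f}=\mathsf T_\varphi(\mathsf T_f-f)$ has order $-1/2$ on weights above $d$. This follows from (A1), because $|f(w)-f(z)|\lesssim\rho(w)^{1/2}/|\kappa_w(z)|$. Therefore, up to a small function,
\[
(N+t)^{-\ell}Z^{*\alpha}h=\sum_\gamma(N+t)^{-k-\ell}\,\mathsf T_{\varphi_\gamma}\xi^\gamma h .
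\]
Each $\xi^\gamma h$ vanishes on $V\cap\B$. By \eqref{eq:v} we may replace $\mathsf T_{\varphi_\gamma}\xi^\gamma h$, at the cost of a small function, by a function $h'$ that vanishes on $V\cap\B$. On the weights involved, $\|h'\|_{\sigma+2k}\lesssim\|h\|_\sigma$. Expand $h'$ by \eqref{eq:atomic} in $H_{t+2k+2\ell}$, and apply Lemma \ref{lem:field} with exponent $k+\ell$. Modulo $M_t$ we obtain an integral of packets with coefficients $O(\rho^{k+\ell+1/2}h'^\sharp)$. This is small by Lemma \ref{lem:packet}(b), and \eqref{eq:transv} follows.

With $\ell=0$, \eqref{eq:transv} gives (b) as before. With $\ell=1$, $\alpha=0$ and $\sigma=t-2$, it gives $\|P_{t+1}q\|_{t+1}\lesssim\|\Lambda q\|_t$, and hence (c). For (a), we may assume by downward induction that it holds at $t+1$. Given $h\in H_t$ vanishing on $V\cap\B$, choose $h_n\in I$ tending to $h$ in $H_{t+1}$. Then $\|Q_th\|_t=\|Q_t(h-h_n)\|_t\lesssim\|h-h_n\|_{t+1}\to0$.
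\end{proof}

\section{Membership in the trace class}\label{sec:trace}

\subsection{Hankel operators}
In this section $t$ runs through $t_0+\mathbb N$. Fix a large $t_1>d+1$ in this set, and put $t'=\max(t,t_1)$. We regard $H_t$ as a subspace of $L^2(\nu_{t'})$, and write $\Pi$ for the projection onto it. For $t<t_1$ this is done through the unitary $H_t\to H_{t_1}$ that multiplies each monomial by a positive constant. Functions on $\B$ act on $L^2(\nu_{t'})$ by multiplication.

After multiplication by the square root of the density, this embedding is an operator $\cW$ as in Lemma \ref{lem:small}, up to a constant. For $t\ge t_1$ it is of type (ii). For $t<t_1$, evaluation at $w$ is given by $F(\ip{\cdot,w})$, where
\[
F(\zeta)=\sum_n\sqrt{(t)_n(t_1)_n}\,\zeta^n/n! .
\]
These coefficients have an asymptotic expansion in the powers $n^{b-1-j}$, where $b=(t+t_1)/2$. Hence $|F(\zeta)|\lesssim|1-\zeta|^{-b}$, and the embedding is of type (i).

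Integrating monomials gives
\[
\Pi\rho\Pi=\frac{t'-d}{N+t'},\quad \Pi\rho^2\Pi=\frac{(t'-d)(t'-d+1)}{(N+t')(N+t'+1)},\quad \Pi\rho^{-1}\Pi=\frac{N+t'-1}{t'-d-1}.
\]
Thus, for $u\in H_t$ and $0\le\theta\le1/2$, uniformly in $t$,
\begin{equation}\label{eq:rho}
\|\rho^{2\theta}u\|\lesssim\|\Lambda^{2\theta}u\|,\quad \|\rho^{-\theta}\Lambda^\theta u\|\lesssim\|u\|,\quad \sqrt t\,\|(1-\Pi)\rho u\|\lesssim\|\Lambda u\|.
\end{equation}
For $f\in\C[z,\bar z]$ put $\Gamma_f=\sqrt t\,(1-Q)fQ$, so that $\sqrt t\,[f,Q]=\Gamma_f-\Gamma_{\bar f}^*$. Put also
\[
F(f,g)=t\,[QfQ,QgQ]=\Gamma_{\bar g}^*\Gamma_f-\Gamma_{\bar f}^*\Gamma_g .
\]

\begin{lemma}\label{lem:hankel}
\begin{enumerate}
\item[(a)] For each $\theta<1/2$, $\Gamma_f=B\Lambda^\theta Q$ for a bounded family $B$. In particular, $\Gamma_f\in\cS^{2m+}$.
\item[(b)] $\Gamma_\rho\in\cS^{m+}$.
\item[(c)] $F(f,g)-t[T_f,T_g]$ belongs to $\cS^{m-}$, and vanishes for $t\ge t_1$.
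\end{enumerate}
\end{lemma}
\begin{proof}
We first make Proposition \ref{prop:est}(b) uniform in $t$. Apply it to $V\times\C\subset\C^{d+1}$, with weight $t_1$ and $\theta=1/2$. The functions $u(z)z_{d+1}^k$ form a copy of $H_t$, with $t=t_1+k$. The quotient module is the orthogonal sum of the corresponding spaces $Q_t$. Multiplication by $z_{d+1}$ acts as $\sqrt{(k+1)/t}\,\jmath$. So, for $q\in Q_t$ and uniformly in $t\ge t_1$,
\begin{equation}\label{eq:uniform}
\sqrt t\,\|P_tZ^\alpha q\|+\sqrt t\,\|P_{t+1}\jmath q\|\lesssim\|\Lambda^{1/2}q\| .
\end{equation}

Write $\Pi f\Pi=\sum c_{\alpha\beta}Z^{*\beta}Z^\alpha+E_f$. For $t\ge t_1$ we have $E_f=0$. In the basis of normalized monomials, $Z_i$ has weights $\sqrt{(\alpha_i+1)/(|\alpha|+t)}$. So for $t<t_1$ the operator $E_f$ has order $-1$, and its commutators with $Z_i$ and $Z_i^*$ have order $-2$.

(a) By \eqref{eq:comm} for the weight $t'$, we have $\|(1-\Pi)\bar z_iu\|\le\|(N+t')^{-1/2}u\|$. The product rule gives $\sqrt t\,\|(1-\Pi)fu\|\lesssim\|\Lambda^{1/2}u\|$. Since $Z_i^*Q\subseteq Q$, we also have $PZ^{*\beta}Z^\alpha Q=PZ^{*\beta}PZ^\alpha Q$. Now use \eqref{eq:uniform}, and Proposition \ref{prop:est}(b) for the finitely many $t<t_1$.

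(b) By \eqref{eq:rho}, only $\sqrt t\,P\Lambda Q$ for $t\ge t_1$ needs attention. Since $\jmath^*Q_{t+1}\subseteq Q_t$, it equals $P_t\jmath^*X$, where $X=\sqrt t\,P_{t+1}\jmath Q_t$. The operator
\[
E_nX=\sqrt t\,(\jmath E_nQ_t-E_nQ_{t+1}\jmath Q_t)
\]
has rank $O((n+1)^m)$, and $\|\jmath^*(1-E_n)\|^2\le t/(n+t)$. With \eqref{eq:uniform}, this gives $\mu_j(\jmath^*X)\lesssim t/(n+t)$ for $j>C(n+1)^m$. The family is also bounded, which proves (b).

(c) Let $t<t_1$. By (a), $T_g$ differs from $\sum c_{\alpha\beta}S^{*\beta}S^\alpha$ by an element of $\cL^{m+}$, where $c_{\alpha\beta}$ are the coefficients of $g$. We have $QE_fQ\in\cL^{m+}$ and
\[
[QE_fQ,S_i]=Q[E_f,Z_i]Q-QE_f\,PZ_iQ\in\cL^{m-}.
\]
The same holds for $S_i^*$, by taking adjoints. The assertion follows.
\end{proof}

We next need a quantitative form of Fuglede's theorem. As in Rosenblum's proof of that theorem, we conjugate by exponentials.

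\begin{lemma}\label{lem:fuglede}
Let $\zeta$ be one of $z_i,\bar z_i$. If $Y\in\cS^{2m+}$ and $[\zeta,Y]\in\cS^{2m-}$, then $[\bar\zeta,Y]\in\cS^{2m-}$.
\end{lemma}
\begin{proof}
For $x\in\C$ let $Y(x)=e^{i\operatorname{Re}(\bar x\zeta)}Ye^{-i\operatorname{Re}(\bar x\zeta)}$. The Laplacian $\nabla^2Y(x)$ is unitarily equivalent to $-[\bar\zeta,[\zeta,Y]]$, which lies in $\cS^q$ for some $q\in[1,2m)$. The commutator $[\bar\zeta,Y]$ is a constant multiple of $\partial_xY(0)$. Cutting off the derivative of the fundamental solution of the Laplacian gives compactly supported integrable functions $k_1,k_2$ such that $\partial_x u(0)=\int k_1u+\int k_2\nabla^2u$ for all smooth $u$. After rescaling,
\[
\partial_xY(0)=\varepsilon\int k_1(x)Y(x/\varepsilon)\,dx+\varepsilon^{-1}\int k_2(x)(\nabla^2Y)(x/\varepsilon)\,dx .
\]
Apply Lemma \ref{lem:split}.
\end{proof}

\begin{lemma}\label{lem:deriv}
For $f,g\in\C[z,\bar z]$ we have $[g,\Gamma_f]\equiv0$ and $\Gamma_{fg}\equiv f\Gamma_g+g\Gamma_f$ modulo $\cS^{2m-}$.
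\end{lemma}
\begin{proof}
Let $K_j=(1-\Pi)\bar z_j\Pi$. Since $Z_j^*Q\subseteq Q$, we have $\Gamma_{\bar z_j}\equiv\sqrt t\,K_jQ$. Since $(1-\Pi)z_i\Pi=0$, we have $[z_i,K_j]\Pi=K_i^*K_j$. This is the commutator \eqref{eq:comm} for the weight $t'$. So, by \eqref{eq:rank},
\[
[z_i,\Gamma_{\bar z_j}]\equiv\sqrt t\,K_i^*K_jQ+K_j\sqrt t\,[z_i,Q]\in\cS^{m+}+\cS^{2d+}\cS^{2m+}\subseteq\cS^{2m-}.
\]
In general $\Gamma_{fg}=\Gamma_f\,QgQ+(1-Q)f\Gamma_g$. Products of two Hankel operators lie in $\cS^{m+}$, so $\Gamma_{fg}\equiv\Gamma_fg+f\Gamma_g$. By symmetry in $f$ and $g$, we get $[f,\Gamma_g]\equiv[g,\Gamma_f]$. Hence $[\bar z_j,\Gamma_{z_i}]\equiv0$. Lemma \ref{lem:fuglede} gives the two remaining cases, $[\bar z_i,\Gamma_{\bar z_j}]\equiv0$ and $[z_j,\Gamma_{z_i}]\equiv0$. Induction on the degrees completes the proof.
\end{proof}

\subsection{The cancellation}
\begin{theorem}\label{thm:traceclass}
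The family $t^m[T_{f_1},\dots,T_{f_{2m}}]$ belongs to $\cS^p$ for some $p<1$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:hankel}(c) it suffices to treat $Y=t^m[Qf_1Q,\dots,Qf_{2m}Q]$. This is a sum of products of $2m$ factors $\Gamma_{f_i}$ or $\Gamma_{\bar f_i}^*$. Regard $\cS^{1+}/\cS^{1-}$ as a module over $\C[z,\bar z]$ by left multiplication. By Lemma \ref{lem:deriv}, the class of $Y$ is $\mathcal Y(df_1,\dots,df_{2m})$, where $\mathcal Y$ is an alternating $\C[z,\bar z]$-multilinear map on polynomial one-forms.

The map $\mathcal Y$ vanishes when one argument is $d\rho$, by Lemma \ref{lem:hankel}(b). It vanishes when one argument is $dg$ or $d\bar g$ with $g\in I$, because $T_g=T_{\bar g}=0$. Let $\mathfrak m$ be one of the minors defining $G_1$. By Cramer's rule, $\mathfrak m$ times any one-form is a combination of the $2c+1$ forms defining $\mathfrak m$ and of $2d-2c-1=2m-1$ fixed coordinate forms. Since $\mathcal Y$ has $2m$ arguments, $\mathfrak m^{2m}\mathcal Y=0$. Thus $GY\in\cS^{1-}$. As $\rho Q\in\cS^{m+}$, we conclude that
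\begin{equation}\label{eq:good}
(G+\rho)Y\in\cS^{1-}.
\end{equation}

It remains to remove the factor $G+\rho$. Put $\varphi=\varepsilon^2/(G+\rho+\varepsilon^2)$, and let $1/4\le\theta<1/2$. The first factor of every product in $Y$ is some $\Gamma_{\bar f_i}^*$. So $Y=Q\Lambda^\theta Y'$, with $Y'\in\cS^{(2m/(2m-1))+}$. Write
\[
Y=Q\varphi\Lambda^\theta Y'+[\varphi,Q]\Lambda^\theta Y'+(1-\varphi)Y .
\]
By \eqref{eq:good}, the last term is $O(\varepsilon^{-2})$ in some $\cS^q$ with $q<1$. So is the middle term, with $q$ independent of $\theta$. Indeed, $[\varphi,Q]=\varepsilon^{-2}\varphi\,[Q,G+\rho]\,\varphi$, the family $\sqrt t\,[Q,G+\rho]$ lies in $\cS^{2m+}$, and $t^{-1/2}\Lambda^\theta\le(N+t)^{-1/4}\in\cS^{4d+}$.

For the first term, \eqref{eq:rho} shows that $Q\varphi\Lambda^\theta$ is $Q\varphi\rho^\theta$ times a bounded family. We have $\varphi\le1_{B_\varepsilon}+\varepsilon$. By Lemma \ref{lem:small} and \eqref{eq:rank}, there is $\delta'>0$ such that $\|\rho^\theta\varphi Q\|_{(p)}\le C_{p,\theta}\,\varepsilon^{\delta'}$ whenever $m/\theta<p\le5m$. Taking $\theta$ close to $1/2$, we see that the first term is $O(\varepsilon^{\delta'})$ in $\cS^p$, for any prescribed $p>1$. Lemma \ref{lem:split} gives $Y\in\cS^{1-}$.
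\end{proof}

\section{Independence of the weight}\label{sec:weight}

In this section $t$ is a fixed admissible weight, and primes refer to the weight $t+1$.

\begin{theorem}\label{thm:equiv}
There is a unitary $U:Q_t\to Q_{t+1}$ such that $U^*S_i'U-S_i\in\cL^{2m-}$ for all $i$.
\end{theorem}
\begin{proof}
Let $R=Q'\jmath|_{Q_t}$. This operator is compact and has dense range. It is injective by Proposition \ref{prop:est}(a). We have $Q'\jmath=RQ$ and $S_i'R=RS_i$.

By Proposition \ref{prop:est}(b), the map $h\mapsto QZ_i'^*h$ extends from $I$ to a bounded operator $A:M_{t+1}\to Q_t$, and $RAh=Q'Z_i'^*h$. For $q\in Q_t$ we have $Rq=q-P'\jmath q$. Therefore
\[
S_i'^*R=R(S_i^*+E),\qquad E=Q(Z_i'^*-Z_i^*)Q-AP'\jmath Q .
\]
By \eqref{eq:rank} and Proposition \ref{prop:est}(c), $E\in\cL^p$ for some $p\in(1,2m)$.

Write $R=U|R|$ and $W=U^*S_i'U$. Then $W|R|=|R|S_i$ and $|R|W=(S_i+E^*)|R|$. Adding these gives
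\[
(W-S_i)|R|+|R|(W-S_i)=E^*|R| .
\]
In an eigenbasis of $|R|$, with eigenvalues $r_a>0$, the matrix of $W-S_i$ is thus the entrywise product of $E^*$ with $(r_b/(r_a+r_b))$. By (A6), $W-S_i\in\cL^p$.
\end{proof}

The next lemma combines Chern--Simons transgression with Voiculescu's method of quasicentral approximate units.

\begin{lemma}\label{lem:stable}
Let $(A_j)$ and $(A_j')$ be $2m$-tuples of bounded operators such that $[A_i,A_j]$ and $[A_i',A_j']$ lie in $\cL^{m+}$, and $A_j'-A_j\in\cL^{2m-}$. Suppose that there are finite rank positive contractions $R_n\to1$ strongly, with $\|[R_n,A_j]\|_{\cL^q}\to0$ for all $q>2m$. If both antisymmetric sums are of trace class, then their traces are equal.
\end{lemma}
\begin{proof}
With anticommuting variables $e_j$, put $A=\sum A_je_j$, $A'=\sum A_j'e_j$, $E=A'-A$ and $A_x=A+xE$. The antisymmetric sums $K$ and $K'$ are the coefficients of $e_1\cdots e_{2m}$ in $A^{2m}$ and $A'^{2m}$. The coefficients of
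\[
A_x^2=(1-x)A^2+xA'^2-x(1-x)E^2
\]
lie in $\cL^{m+}$. Moreover,
\[
\frac d{dx}A_x^{2m}=A_xC_x+C_xA_x,\qquad C_x=\sum_{k=0}^{m-1}A_x^{2k}EA_x^{2m-2-2k}.
\]
Hence $K'-K=\sum_j\int_0^1[A_{x,j},C_{x,j}]\,dx$, where the $C_{x,j}$ are, up to sign, the coefficients of $C_x$. By H\"older's inequality they are bounded in the class dual to $\cL^q$, for some finite $q>2m$. Since $A_j'-A_j\in\cL^q$, we have $[R_n,A_{x,j}]\to0$ in $\cL^q$, uniformly in $x$. So
\[
\tr(K'-K)=\lim_n\tr R_n(K'-K)=\lim_n\sum_j\int_0^1\tr\big([R_n,A_{x,j}]C_{x,j}\big)\,dx=0 .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:weight}
The operator $[T_{f_1},\dots,T_{f_{2m}}]$ has the same trace on $Q_t$ and on $Q_{t+1}$.
\end{corollary}
\begin{proof}
Take $A_j=T_{f_j}$ and $A_j'=U^*T'_{f_j}U$. Modulo $\cL^{m+}$, $T_f$ is a polynomial in $S$ and $S^*$ that does not depend on $t$. In view of Theorems \ref{thm:traceclass} and \ref{thm:equiv}, we only need to supply $R_n$. Let $\phi_n=(1-N/n)_+$ and $R_n=Q\phi_nQ$. Then
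\[
[S_i,R_n]=Q[Z_i,\phi_n]Q+Q\phi_nPZ_iQ .
\]
The first term has norm $O(1/n)$ and rank $O(n^m)$. The second tends to $QPZ_iQ=0$ in $\cL^q$ for $q>2m$, because $PZ_iQ\in\cL^q$.
\end{proof}

\section{Computation of the trace}\label{sec:limit}

Put $Y_t=t^m[T_{f_1},\dots,T_{f_{2m}}]$ for $t\ge t_1$. By Corollary \ref{cor:weight}, the trace at the weight $t_0$ equals $\lim_{t\to\infty}t^{-m}\tr Y_t$.

Let $\lambda\in\B$ be a smooth point of $V$ of local dimension $m$. Choose an automorphism $\Phi_\lambda$ of $\B$, depending locally smoothly on $\lambda$, that takes $0$ to $\lambda$ and whose differential at $0$ takes $\C^m\times0$ to $T_\lambda V$. Let $d\tau_V$ be the volume form of $V$ in the invariant metric. Define $\gamma$ on $V$ by
\[
\gamma\,d\tau_V=m!\,(2i)^{-m}\,df_1\wedge\dots\wedge df_{2m}.
\]

\begin{lemma}\label{lem:fock}
If $v\in\C^{d-m}$ and $w=\Phi_\lambda(0,v/\sqrt t)$, then $\ip{Y_tk_w,k_w}\to\gamma(\lambda)e^{-|v|^2}$ as $t\to\infty$.
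\end{lemma}
\begin{proof}
Apply the unitary weighted composition operator of $\Phi_\lambda$ on $L^2(\nu_t)$, and then dilate the variable by $\sqrt t$. In the new variable $x$, the density is $c_tt^{-d}(1-|x|^2/t)_+^{t-d-1}$, which tends to $\pi^{-d}e^{-|x|^2}$. Multiplying by the square roots of the densities, we regard all the spaces as subspaces of $L^2(\C^d)$.

Call a family $u_t$ \emph{tame} if $|u_t(x)|\le Ce^{C|x|}$ and $u_t$ converges pointwise. Tame families converge in norm, and their products are tame. For $f\in\C[z,\bar z]$, the family $\ell_t=\sqrt t\,\big(f(\Phi_\lambda(x/\sqrt t))-f(\lambda)\big)$ is tame. Its limit $\ell_f$ is the differential of $f\circ\Phi_\lambda$ at $0$.

Let $Q_\infty$ be the Fock space of holomorphic functions of $x_1,\dots,x_m$. It is spanned by the functions $e^{\ip{x,y}}$, $y\in\C^m\times0$. Each is the limit of a tame family in $Q_t$, namely $(1-\ip{x,y_t}/t)^{-t}$, where $y_t\in\sqrt t\,\Phi_\lambda^{-1}(V\cap\B)$ tends to $y$.

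The complement of $Q_\infty$ is spanned by two kinds of functions, and each is the limit of a tame family orthogonal to $Q_t$. The first kind is $x_jp(x)$, with $j>m$ and $p\in\cA$. Here we use $\ell_tp$, for $f\in I$ with $\ell_f=x_j$. The second kind is $p-\Pi_\infty p$, where $p\in\C[x,\bar x]$ and $\Pi_\infty$ projects onto the holomorphic functions. Here we use $p-\Pi_tp$, a polynomial of bounded degree with convergent coefficients.

It follows that $Q_t\to Q_\infty$ strongly. The operators $\Gamma_f=(1-Q_t)\ell_tQ_t$ are uniformly bounded, by Lemma \ref{lem:hankel}. Testing on the tame families above, we see that they and their adjoints converge strongly to $(1-Q_\infty)\ell_fQ_\infty$ and its adjoint. For $j\le m$, the compressions of $x_j$ and $\bar x_j$ to $Q_\infty$ are $x_j$ and $\partial/\partial x_j$. For $j>m$ they are zero. Hence, strongly,
\[
F(f,g)\to\sum_{j\le m}\Big(\frac{\partial\ell_f}{\partial\bar x_j}\frac{\partial\ell_g}{\partial x_j}-\frac{\partial\ell_f}{\partial x_j}\frac{\partial\ell_g}{\partial\bar x_j}\Big)Q_\infty .
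\]
So $Y_t$ tends strongly to a scalar multiple of $Q_\infty$. The scalar is an alternating form in the restrictions of the $\ell_{f_j}$ to $\C^m$. It equals $m!$ on $(\bar x_1,x_1,\dots,\bar x_m,x_m)$, so it is $\gamma(\lambda)$. Finally, up to a unimodular factor, $k_w$ tends to the normalized Fock kernel at $(0,v)$. The projection of that kernel onto $Q_\infty$ has squared norm $e^{-|v|^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Membership in the trace class follows from Theorem \ref{thm:traceclass}. For $\varphi\in C_c(\B)$ we claim that
\begin{equation}\label{eq:szego}
t^{-m}\tr(\varphi Y_t)=t^{-m}c_t\int\varphi(w)\ip{Y_tk_w,k_w}\,d\tau(w)\longrightarrow\pi^{-m}\int_V\varphi\gamma\,d\tau_V .
\end{equation}
We have $c_t\sim(t/\pi)^d$, and $|\ip{Y_tk_w,k_w}|\lesssim\|Qk_w\|^2\lesssim\Theta_t(w)$. By \eqref{eq:interior}, a small neighbourhood of the singular set contributes arbitrarily little. A compact set missing the $m$-dimensional components contributes nothing in the limit. By a partition of unity we may therefore assume that $\varphi$ is supported in a tubular chart $w=\Phi_\lambda(0,v/\sqrt t)$. There
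\[
d\tau=t^{m-d}(1+o(1))\,d\tau_V(\lambda)\,dv,\qquad \Theta_t(w)\lesssim(1+|v|)^{-J},
\]
with a bounded factor $1+o(1)$. Lemma \ref{lem:fock} and dominated convergence give \eqref{eq:szego}.

It remains to see that no mass escapes to the sphere. Let $0\le\varphi\le1$, with $\varphi=1$ on $\{\rho\ge\eta\}$. By Lemma \ref{lem:hankel}(a), $Y_t$ is $Q\Lambda^{1/4}$ times a bounded family. The same lemma and polynomial approximation give $\|[\varphi,Q]\|\to0$. By \eqref{eq:rho},
\[
\limsup_t\|(1-\varphi)Y_t\|\lesssim\limsup_t\|(1-\varphi)\Lambda^{1/4}\Pi\|\lesssim\eta^{1/4}.
\]
With $p<1$ as in Theorem \ref{thm:traceclass}, we obtain
\[
\limsup_t t^{-m}\|(1-\varphi)Y_t\|_{\cL^1}\le\limsup_t\|(1-\varphi)Y_t\|^{1-p}\,t^{-m}\|Y_t\|_{\cL^p}^p\lesssim\eta^{(1-p)/4}.
\]
Letting $\eta\to0$ gives $\lim t^{-m}\tr Y_t=\pi^{-m}\int_{V\cap\B}\gamma\,d\tau_V$, which is \eqref{eq:main}.
\end{proof}

\section{Concluding remarks}

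We have not proved \eqref{eq:main} for non-transversal varieties when $1\le t<d$. Admissibility entered only through Proposition \ref{prop:est}, and that proposition can fail in this range. For example, the variety $z_1^2+\dots+z_d^2=1$ misses $\B$, but touches its boundary along the real unit sphere. If $d\ge4$, the kernel $(1-\ip{x,y})^{-1}$ is integrable over that sphere. Integration over the sphere is then a nonzero bounded functional on $H_1$ that annihilates $I$. So $Q_1\ne0$, although $V\cap\B$ is empty. To treat every variety in the Drury--Arveson space, one would have to show that such boundary modules contribute no trace.

It is also natural to ask for the formula when $V$ is only an analytic set in a neighbourhood of $\overline\B$. Our division theorem uses the Hilbert function of $I$, so this requires a further argument.

\appendix
\section{The classical results used}

\noindent\textbf{(A1)} \emph{The Forelli--Rudin estimates} \cite[Theorems 1.12 and 2.10]{Zh}. Let $d<\sigma<2b-d$. Then $\int|\kappa_w|^{2b}\rho^\sigma d\tau\lesssim\rho(w)^\sigma$, and the operator $c\mapsto\int c(w)|\kappa_w|^b\,d\tau(w)$ is bounded on $L^2(\rho^\sigma d\tau)$.

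\smallskip\noindent\textbf{(A2)} \emph{The Bigatti--Hulett theorem} \cite{Bi,Hu}. Among homogeneous ideals with a given Hilbert function, the lexicographic ideal has the largest graded Betti numbers.

\smallskip\noindent\textbf{(A3)} \emph{Algebraic and analytic ideals} \cite{Se}. The local rings of holomorphic germs are flat over $\cA$. The polynomials vanishing on $V$ generate the ideal of germs vanishing on $V$.

\smallskip\noindent\textbf{(A4)} \emph{Douady's privileged neighbourhoods} \cite[\S7]{Dy}. Consider a finite free resolution of a coherent analytic sheaf near a point of $\C^d$. The point has arbitrarily small compact polycylindrical neighbourhoods $F$ with the following property. The complex of sections that are continuous on $F$ and holomorphic in its interior is exact in positive degrees, and all its differentials have closed complemented ranges.

\smallskip\noindent\textbf{(A5)} \emph{Volumes and distances} \cite{BCR,Ch,YC}. A semialgebraic set of dimension at most $k$ has $k$-volume at most $Cr^k$ in any ball of radius $r$. Here $C$ depends only on the ambient dimension and on the number and degrees of the defining polynomials. If the set is bounded, it is covered by $O(r^{-k})$ balls of radius $r\le1$. If $f,g$ are continuous semialgebraic functions on a compact semialgebraic set, and $f$ vanishes where $g$ does, then $|f|\le C|g|^\gamma$ for some $\gamma>0$ (\L ojasiewicz). A complex variety of pure dimension $e$ has volume at least $\pi^e/e!$ in the unit ball about any of its points (Lelong).

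\smallskip\noindent\textbf{(A6)} \emph{A Schur multiplier} \cite{Da}. For positive numbers $r_a$ and $1<p<\infty$, entrywise multiplication by the matrix $\big((r_a-r_b)/(r_a+r_b)\big)$ is bounded on $\cL^p$.

\end{document}
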